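\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\title{Irreducible Morse functions and Waldhausen's theorem in dimension five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a Morse function on the $5$-sphere, with saddles of index $2$ and $3$ only, which is ``irreducible'': no deformation cancels a pair of critical points of these indices without first creating one. So the cancellation theorem proved by Waldhausen for $S^3$, and by Smale for $S^{2k+1}$ with $k\geq 3$, is false in the one remaining odd dimension. We find infinitely many such functions on every closed simply connected $5$-manifold, and we show that perfect Morse functions on such manifolds need not be unique.
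\end{abstract}

\maketitle

\section{Introduction}

In this paper we use exotic $4$-manifolds to answer a question in the Morse theory of closed $5$-manifolds: can a function with superfluous critical points always be simplified without first being made more complicated? Before stating the results, we recall what happens in the other odd dimensions. All manifolds and maps are smooth.

\subsection{Cancellation without births}
A generic path of functions on a closed manifold consists of Morse functions, except at finitely many moments when a pair of critical points of adjacent indices $(i,i+1)$ is born or dies. We say that a Morse function on a closed $(2k+1)$-manifold has {\em genus $g$} if its critical points are one minimum, one maximum, $g$ points of index $k$ and $g$ points of index $k+1$. When $k=1$, such a function gives a Heegaard diagram of genus $g$. Consider the following statement.

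\smallskip
\noindent
$(W_k)$ \ {\em Every Morse function of genus $g$ on $S^{2k+1}$ can be deformed, without births, to a function with two critical points.}
\smallskip

Statement $(W_1)$ is Waldhausen's theorem on Heegaard splittings of $S^3$ \cite{Waldhausen}. For $k\geq 3$ the statement follows from Smale's proof of the $h$-cobordism theorem \cite{Smale, Milnor}: handle slides diagonalize the intersection matrix, and the Whitney trick does the rest. Neither proof applies when $k=2$, and to our knowledge this case has remained open. We show that it is false, even if births of all other indices are permitted.

Call a Morse function on a $5$-manifold {\em irreducible} if, in every generic path starting from it, any death of index $(2,3)$ is preceded by a birth of index $(2,3)$.

\begin{thm}\label{thm:sphere}
There is an irreducible Morse function of positive genus on $S^5$. In particular, $(W_2)$ is false.
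\end{thm}

\begin{remark}
It is well known that handles of index $2$ and $3$ need not cancel in dimension five. Donaldson \cite{Donaldson} found $h$-cobordisms that are not products, Morgan and Szab\'o \cite{MS} showed that their complexity is unbounded, and Freedman, Krushkal and Lidman \cite{FKL} found a compact $5$-manifold, homotopy equivalent to a wedge of $2$-spheres, that cannot be built from handles of index at most $2$. In these examples the obstruction belongs to the $5$-manifold and is detected on its boundary. In Theorem \ref{thm:sphere} the manifold is standard and the obstruction belongs to the function. Deleting the two extrema gives a handle decomposition of the {\em product} $h$-cobordism $S^4\times[0,1]$ in which nothing cancels.
\end{remark}

\begin{remark}
Kim \cite{Kim} has developed Heegaard diagrams for $5$-manifolds, and has shown that any two diagrams of the same manifold are related by isotopies, handle slides, diffeomorphisms and three kinds of stabilization. Theorem \ref{thm:sphere} shows that the stabilization which changes the central $4$-manifold cannot be left out, even for $S^5$.
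\end{remark}

\subsection{Uniqueness of Morse functions}
Call two Morse functions on a $5$-manifold $M$ {\em equivalent} if, after one of them is composed with a diffeomorphism of $M$, they are joined by a generic path with no birth or death of index $(2,3)$. In particular, functions joined by a path of Morse functions are equivalent. Theorem \ref{thm:sphere} is a special case of the following result.

\begin{thm}\label{thm:general}
Let $M$ be a closed simply connected $5$-manifold. For infinitely many $g$, there are infinitely many pairwise inequivalent irreducible Morse functions of genus $g$ on $M$.
\end{thm}

The same construction applies to functions with the least possible number of critical points. In high dimensions, the uniqueness of such functions on simply connected manifolds was studied by Matumoto \cite{Matumoto}. In dimension three, $\#_g (S^1\times S^2)$ has a unique Heegaard splitting of genus $g$ \cite{Waldhausen}. The five-dimensional counterpart fails.

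\begin{thm}\label{thm:perfect}
For infinitely many $g$, the manifold $\#_g(S^2\times S^3)$ has infinitely many pairwise inequivalent perfect Morse functions.
\end{thm}

\subsection{Spheres in the middle level}\label{sec:outline}
The middle level of a Morse function on a $5$-manifold is a $4$-manifold $Z$ containing two systems of $2$-spheres of square zero, one from the $2$-handles and one from the $3$-handles. A homologically essential sphere of square zero forces the Seiberg--Witten invariants to vanish \cite{FS}, and the obstruction in \cite[Proposition 2.1]{FKL} comes from applying this to the belt spheres of $2$-handles. Here there are two systems of spheres, hence two reasons for vanishing. We compare them by counting solutions along a path of metrics from one to the other. The count is unchanged by handle slides, and it is zero if a pair of handles cancels.

The analytic tools are known. Counts along paths of metrics are due to Ruberman \cite{Ru98, Ru01}, who used them to separate metrics of positive scalar curvature. The neck estimate is that of Kronheimer and Mrowka \cite{KM}, and Konno \cite{Konno} used it for configurations of disjoint surfaces. The closest earlier result is Baraglia's \cite{Baraglia}: a diffeomorphism with non-zero Seiberg--Witten invariant does not preserve the isotopy class of a surface that violates the adjunction inequality. See also Auckly and Ruberman \cite{AR}. The diffeomorphisms that we use come from Baraglia and Konno \cite{BK}. The new step is to make the count an invariant of a handle decomposition of a closed $5$-manifold and an obstruction to cancellation.

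Our invariant is zero after one birth of index $(2,3)$. This leaves the following question, which we do not answer.

{\bf Question}. {\em Is there a Morse function on $S^5$ for which every deformation to a function with two critical points has more than one birth of index $(2,3)$?}

\section{Handle moves and the sphere graph}\label{sec:handles}

This section is purely topological. It reduces irreducibility to a statement about the components of a graph.

\subsection{The middle level}
Let $\HH$ be a handle decomposition of a closed simply connected $5$-manifold $M$, with handles attached in order of increasing index. Let $H$ be the union of the handles of index at most $2$, and call $Z=\partial H$ the {\em middle level}. Let $A=\{A_i\}$ be the belt spheres of the $2$-handles and $B=\{B_j\}$ the attaching spheres of the $3$-handles. Each system consists of disjoint $2$-spheres in $Z$ with trivial normal bundles. We use the following standard facts.

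\smallskip
\noindent
{\bf Facts}:
\begin{enumerate}
\item $Z$ is connected and simply connected, and each of $A$ and $B$ spans a Lagrangian subspace of $H_2(Z;\Q)$. So $Z$ has signature zero, and we set $g(\HH)=b^+(Z)$.
\item If $\HH$ comes from a Morse function of genus $g$, then $Z$ is a connected sum of $g$ $S^2$-bundles over $S^2$, and $g(\HH)=g$.
\item Along a generic path of functions, with a generic path of gradient-like vector fields, the handle decomposition changes by isotopies, handle slides, and the creation and cancellation of pairs of handles. Pairs of index $(i,i+1)$ are created and cancelled exactly at the births and deaths of that index.
\end{enumerate}

For (1), note that $M$ is obtained from $Z\times[0,1]$ by attaching handles of index at least $3$ on both sides. The cocores of the $2$-handles generate $H_3(H,Z;\Q)$, so $A$ spans the kernel of $H_2(Z;\Q)\to H_2(H;\Q)$, which is Lagrangian by duality. Turning $\HH$ upside down gives the statement for $B$. Fact (2) holds because circles in $S^4$ are unknotted and unlinked. Fact (3) is Cerf theory \cite{Cerf, HW}; see \cite{Kim} for its effect on $(Z,A,B)$.

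A cohomology class that vanishes on a Lagrangian subspace is dual to an element of that subspace, so it has square zero. Thus (1) has the following consequence:
\begin{equation}\label{eq:lagrangian}
\text{if $c\in H^2(Z;\Q)$ and $c^2\neq 0$, then $c$ is non-zero on some $A_i$ and on some $B_j$.}
\end{equation}

\subsection{The sphere graph}
Call an embedded $2$-sphere in $Z$ {\em essential} if its normal bundle is trivial and its class in $H_2(Z;\Q)$ is non-zero. Let $\Gamma(Z)$ be the graph whose vertices are the essential spheres, with an edge between any two that are disjoint. Two nearby stages of an isotopy are both disjoint from a parallel copy of one of them, so isotopic spheres lie in the same component of $\Gamma(Z)$.

Suppose that $g(\HH)\geq 1$. The system $A$ has essential members, and they are pairwise disjoint. They therefore lie in a single component $\alpha(\HH)$ of $\Gamma(Z)$. In the same way $B$ determines a component $\beta(\HH)$.

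\begin{lemma}\label{lem:moves}
Up to diffeomorphism, the triple $(Z,\alpha(\HH),\beta(\HH))$ is unchanged by every handle move other than the creation or cancellation of a pair of index $(2,3)$.
\end{lemma}

\begin{proof}
Isotopies of attaching maps, slides of $1$- and $4$-handles, and the creation or cancellation of pairs of index $(0,1)$ or $(4,5)$ change $(Z,A,B)$ only by a diffeomorphism and by isotopies of the two systems.

A slide of $3$-handles replaces one member of $B$ by the result of tubing it to a parallel copy of another member. Every sphere of the new system is disjoint from a suitable parallel copy of any given sphere of the old system. Both systems have essential members, so $\beta$ does not change. Creating a pair of index $(3,4)$ adds to $B$ a sphere that bounds a ball, and leaves $Z$ and the other spheres as they were. Cancelling such a pair is, after slides, the inverse operation.

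The remaining moves are slides of $2$-handles and the creation or cancellation of pairs of index $(1,2)$. They become the moves just considered when $\HH$ is turned upside down.
\end{proof}

\begin{lemma}\label{lem:cancel}
If $g(\HH)\geq 2$ and $\HH$ contains a cancelling pair of index $(2,3)$, then $\alpha(\HH)=\beta(\HH)$.
\end{lemma}

\begin{proof}
Say $A_1$ and $B_1$ meet transversely in a single point $x$. Then $A_1$ is essential. If another member $B_j$ meets $A_1$ at a point $y$, choose an arc in $A_1$ from $y$ to $x$ that avoids the other points of $B$. Sliding $B_j$ over $B_1$ along this arc removes $y$ and creates no new intersection with $A_1$. We may therefore assume that every $B_j$ with $j\neq 1$ is disjoint from $A_1$; by Lemma \ref{lem:moves}, this does not change $\beta(\HH)$. Since $B$ spans a subspace of dimension at least $2$, one of these $B_j$ is essential. It is adjacent to $A_1$ in $\Gamma(Z)$.
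\end{proof}

Together with Fact (3), the two lemmas show that {\em a Morse function whose handle decomposition has $g(\HH)\geq 2$ and $\alpha(\HH)\neq\beta(\HH)$ is irreducible}. Indeed, the inequality persists until the first birth or death of index $(2,3)$, so that event cannot be a death.

\section{A Seiberg--Witten count between two spheres}\label{sec:count}

In this section $Z$ is a closed, oriented, simply connected $4$-manifold with signature zero and $g=b^+(Z)\geq 3$. Let $\CC(Z)$ be the set of characteristic classes $c\in H^2(Z;\Z)$ with $c^2=4g$. Each such class determines a spin$^c$ structure, whose Seiberg--Witten moduli space has formal dimension
\[
\tfrac14\big(c^2-2\chi(Z)\big)=-1.
\]
An essential sphere $S$ is {\em $c$-essential} if $\langle c,[S]\rangle\neq 0$. For an orientation-preserving diffeomorphism $\varphi$ of $Z$ that fixes $c$, we write $SW(\varphi,c)\in\Z/2$ for the families Seiberg--Witten invariant of its mapping torus \cite{BK}.

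\begin{proposition}\label{prop:count}
For $c\in\CC(Z)$ and $c$-essential spheres $S,S'$ there is an integer $n_c(S,S')$ with the following properties.
\begin{enumerate}
\item[(a)] $n_c(S,S'')=n_c(S,S')+n_c(S',S'')$.
\item[(b)] $n_c(S,S')=0$ if $S$ and $S'$ lie in the same component of $\Gamma(Z)$.
\item[(c)] If $\varphi$ is an orientation-preserving diffeomorphism, then $n_{\varphi_*c}(\varphi S,\varphi S')=\pm n_c(S,S')$. The sign is $+$ if $\varphi$ acts trivially on homology.
\item[(d)] If moreover $\varphi_*c=c$, then $n_c(S,\varphi S)\equiv SW(\varphi,c) \pmod 2$.
\item[(e)] For fixed $S$ and $S'$, there are only finitely many $c$ for which $n_c(S,S')$ is defined and non-zero.
\end{enumerate}
\end{proposition}

The proof is given in Section \ref{sec:proofcount}, after some preparation.

\subsection{Counting along paths}\label{sec:paths}
A {\em parameter} is a pair $p=(h,\eta)$, where $h$ is a Riemannian metric and $\eta$ is a real $2$-form. We write the Seiberg--Witten equations for a connection and a spinor $\psi$ as
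\[
D\psi=0,\qquad (F-\eta)^+=q(\psi).
\]
Here $F$ is the real curvature form of the determinant line, so that $[F]=2\pi c$, and $q$ is the usual quadratic map. Call $p$ {\em empty} for $c$ if there is no solution, reducible or irreducible.

Fix a homology orientation. Given two empty parameters $p$ and $p'$, the solutions along a generic path from $p$ to $p'$ form, modulo gauge, a finite set of signed points. Let $n_c(p,p')$ be their total. Since $b^+(Z)\geq 3$, generic paths and generic homotopies of paths avoid the reducible solutions, and the total does not depend on the path \cite{Ru01}.

By construction, $n_c$ is additive under concatenation, and it vanishes when $p$ and $p'$ are joined by a path of empty parameters. It is natural under orientation-preserving diffeomorphisms, up to the sign by which they change the homology orientation. If $\varphi_*c=c$, a path from $p$ to $\varphi_*p$ is a family of parameters on the mapping torus, and so
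\begin{equation}\label{eq:torus}
n_c(p,\varphi_*p)\equiv SW(\varphi,c)\pmod 2
\end{equation}
for every empty $p$.

We will need the standard a priori estimate. Let $s$ be the scalar curvature of $h$. For any solution, the Weitzenb\"ock formula gives $\int|\psi|^4\leq\int w\,|\psi|^2$, where
\[
w=\max\{\kappa|\eta|-s,\,0\}
\]
and $\kappa>0$ is a universal constant. By the Cauchy--Schwarz inequality, $\int|\psi|^4\leq \int w^2$. Now suppose that $\eta$ is closed, and put $G=F-\eta$. Then $G$ is closed, and $|G^+|^2$ is a universal multiple of $|\psi|^4$. Hence
\begin{equation}\label{eq:energy}
\int_Z|G|^2\;=\;2\int_Z|G^+|^2-[G]^2\;\leq\;\kappa'\int_Z w^2-(2\pi c-[\eta])^2
\end{equation}
for another universal constant $\kappa'$.

\subsection{Long necks}
A {\em neck} is an embedding $\nu\colon[-1,1]\times S^1\times S^2\to Z$. We write $[\nu]\in H_2(Z)$ for the class of its $S^2$ factor. Give $S^1$ length one, and give $S^2$ the unit round metric, with area form $\omega$. A parameter $(h,\eta)$ is {\em standard on $\nu$} if, on the neck, $h$ is the product metric and $\eta=\lambda\omega$ for a constant $\lambda$ with $\kappa|\lambda|\leq 2$. The product metric has scalar curvature $2$, so $w$ then vanishes on the neck. The parameters that are standard on $\nu$ form a convex set.

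To {\em stretch} such a parameter by $R\geq 0$ along $\nu$, replace $dt^2$ on $[-1,1]$ by $(1+R\,b(t))^2dt^2$, where $b\geq 0$ is a fixed bump function of integral one. The neck is then isometric to a product of length $2+R$. The form $\eta$ is unchanged, and $w$ still vanishes on the neck.

\begin{lemma}\label{lem:neck}
Let $\nu_1,\dots,\nu_m$ be disjoint necks, and let $K$ be a compact family of parameters $(h,\eta)$ that are standard on all of them. Suppose that, throughout $K$, the form $\eta$ is closed and $\langle 2\pi c-[\eta],[\nu_1]\rangle\neq 0$. Then there is an $R_0$ such that every member of $K$ becomes empty for $c$ when it is stretched by at least $R_0$ along $\nu_1$ and by arbitrary amounts along the other necks.

If $\eta=0$ throughout $K$, one $R_0$ works for all $c\in\CC(Z)$ with $\langle c,[\nu_1]\rangle\neq 0$.
\end{lemma}

\begin{proof}
The function $w$ is supported away from the necks, where stretching changes nothing. So the right side of \eqref{eq:energy} is bounded by a constant $C$ that depends only on $K$ and $c$. Choose $\delta>0$ with $|\langle 2\pi c-[\eta],[\nu_1]\rangle|\geq\delta$ on $K$. Suppose that there is a solution after stretching by $R$ along $\nu_1$. On each sphere $\{(t,\theta)\}\times S^2$ of this neck we have $|\int G|\geq\delta$, and hence $\int|G|^2\geq \delta^2/4\pi$. Integrating over $t$ and $\theta$ gives $R\,\delta^2/4\pi\leq C$. Any $R_0>4\pi C/\delta^2$ will therefore do.

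If $\eta=0$, we can take $\delta=2\pi$, and $C$ is independent of $c$ because $c^2=4g$.
\end{proof}

Suppose that $\langle c,[\nu]\rangle\neq 0$. Choose a parameter $(h,0)$ that is standard on $\nu$ and stretch it by a sufficiently large amount. By Lemma \ref{lem:neck} the result $p_\nu$ is empty. By convexity and the same lemma, any two parameters obtained in this way are joined by a path of empty parameters. So for two such necks the integer
\[
n_c(\nu,\nu')=n_c(p_\nu,p_{\nu'})
\]
is well defined. The next lemma allows us to pass through necks on which $c$ vanishes.

\begin{lemma}\label{lem:chain}
Let $\nu_0,\dots,\nu_m$ be necks whose classes in $H_2(Z;\Q)$ are non-zero, with $\nu_l$ disjoint from $\nu_{l+1}$ for each $l$. If $c$ is non-zero on $[\nu_0]$ and on $[\nu_m]$, then $n_c(\nu_0,\nu_m)=0$.
\end{lemma}

\begin{proof}
We may assume that $m\geq 1$. Choose a small generic class $a\in H^2(Z;\R)$, so that
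\[
0<|\langle a,[\nu_l]\rangle|<\min\{2\pi,\,8\pi/\kappa\}\qquad\text{for all } l.
\]
Since $c$ is integral, $2\pi c-a$ is non-zero on every $[\nu_l]$. For the same reason, $2\pi c-\tau a$ is non-zero on $[\nu_0]$ and on $[\nu_m]$ for all $\tau\in[0,1]$.

Let $P_l$ be the convex set of parameters $(h,\eta)$ that are standard on $\nu_l$ and have $\eta$ closed with $[\eta]=a$. The second cohomology of a neck is generated by $\omega$. So a representative of $a$ can be changed by an exact form, supported near $\nu_l$, to make it equal to $\frac1{4\pi}\langle a,[\nu_l]\rangle\,\omega$ on $\nu_l$. As $\nu_l$ and $\nu_{l+1}$ are disjoint, we can therefore choose $p_l=(h_l,\eta_l)\in P_l\cap P_{l+1}$ for $0\leq l<m$.

Fix a large $R$ and form the following path. Start from $(h_0,0)$, stretched by $R$ along $\nu_0$. Turn on the perturbation $\tau\eta_0$ as $\tau$ goes from $0$ to $1$. Stretch along $\nu_1$ from $0$ to $R$, and then undo the stretching along $\nu_0$. Keeping $\nu_1$ stretched, move linearly from $p_0$ to $p_1$ within $P_1$. Stretch along $\nu_2$, undo the stretching along $\nu_1$, and continue in this way. We arrive at $p_{m-1}$, stretched along $\nu_m$ alone. Finally, turn off the perturbation $\eta_{m-1}$.

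The path has finitely many segments. On each of them some neck is stretched by $R$, and the hypotheses of Lemma \ref{lem:neck} hold for that neck. For $R$ large the whole path therefore consists of empty parameters. It runs from $p_{\nu_0}$ to $p_{\nu_m}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}}\label{sec:proofcount}

\begin{proof}
A {\em neck around} an essential sphere $S$ is a collar of the boundary of a tubular neighborhood $D^2\times S^2$ of $S$, chosen to miss $S$. Its class is $[S]$. For $c$-essential $S$ and $S'$, define $n_c(S,S')=n_c(\nu,\nu')$, where $\nu$ and $\nu'$ are necks around $S$ and $S'$. Any two necks around $S$ are disjoint from a third one that lies closer to $S$. By Lemma \ref{lem:chain} and additivity, the definition does not depend on the choice of necks.

Properties (a), (c) and (d) follow from Section \ref{sec:paths}, since we may take $p_{\varphi\nu}=\varphi_*p_\nu$. For (b), take a path from $S$ to $S'$ in $\Gamma(Z)$, and choose necks very close to its vertices. Consecutive necks are disjoint, so Lemma \ref{lem:chain} applies.

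For (e), the last part of Lemma \ref{lem:neck} lets us use the same $p_\nu$ and $p_{\nu'}$ for all the classes $c$ in question. Join them by a fixed path of metrics, with $\eta=0$. By \eqref{eq:energy}, the curvature of any solution along this path has $L^2$ norm bounded independently of $c$. The metrics on the path are uniformly equivalent, so $c$ then lies in a fixed bounded subset of $H^2(Z;\R)$. Thus, for all but finitely many $c$, the path consists of empty parameters.
\end{proof}

\subsection{An invariant of handle decompositions}\label{sec:norm}
Let $\HH$ be a handle decomposition of a closed simply connected $5$-manifold with $g(\HH)\geq 3$, and orient its middle level $Z$. By \eqref{eq:lagrangian}, for each $c\in\CC(Z)$ there are $c$-essential spheres $A_i$ and $B_j$. Put
\[
n_c(\HH)=n_c(A_i,B_j).
\]
By (a) and (b), this integer depends only on $c$ and on the components $\alpha(\HH)$ and $\beta(\HH)$, and it is zero if they coincide. By (e), it is non-zero for only finitely many $c$. We define
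\[
\|\HH\|=\max|n_c(\HH)|,
\]
where the maximum is over both orientations of $Z$ and all $c\in\CC(Z)$; if there is no such $c$, we set $\|\HH\|=0$. By (c), this number depends only on the diffeomorphism type of $(Z,\alpha(\HH),\beta(\HH))$. Combining this with Section \ref{sec:handles}, we obtain the following.

\begin{proposition}\label{prop:invariant}
For Morse functions with $g(\HH)\geq 3$, the integer $\|\HH\|$ is an invariant of the equivalence class. If $\|\HH\|\neq 0$, the function is irreducible. \qed
\end{proposition}

\section{The Morse functions: proofs of Theorems \ref{thm:sphere}, \ref{thm:general} and \ref{thm:perfect}}\label{sec:construction}

We cut a $5$-manifold along its middle level and reglue by powers of a diffeomorphism. The manifold will not change, but the handle decomposition will.

\subsection{The gluing map}
We use the following results.

\smallskip
\noindent
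{\bf Facts}:
\begin{enumerate}
\setcounter{enumi}{3}
\item Let $Z_0$ be a closed, oriented, simply connected $4$-manifold. For arbitrarily large $N$ there is a diffeomorphism
\[
Z_0\,\#\,N(S^2\times S^2)\;\cong\;X\,\#\,(S^2\times S^2),
\]
where $b^+(X)>1$, and $X$ has a spin$^c$ structure of formal dimension zero whose Seiberg--Witten invariant is odd.
\item If $X$ is closed and simply connected, with indefinite intersection form, then every automorphism of the intersection form of $X\#(S^2\times S^2)$ is induced by a diffeomorphism.
\item Let $\rho$ be an orientation-preserving diffeomorphism of $S^2\times S^2$ that is the identity on a ball and acts by $-1$ on $H^2$. Let $X$ be closed, oriented and simply connected, with $b^+(X)>1$, and let $c$ be the first Chern class of a spin$^c$ structure on $X$ of formal dimension zero. Extend $c$ by zero to $X\#(S^2\times S^2)$. Then $SW(\mathrm{id}_X\#\rho,\,c)\equiv SW(X,c)\pmod 2$.
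\end{enumerate}

When $Z_0$ is a connected sum of copies of $S^2\times S^2$, Fact (4) is due to Hanke, Kotschick and Wehrheim \cite{HKW}. Their manifolds $X$ are symplectic, so the invariant of the canonical class is $\pm1$ by Taubes' theorem \cite{Taubes}. This case suffices for Theorems \ref{thm:sphere} and \ref{thm:perfect}, and for Theorem \ref{thm:general} when $M$ is spin. The general case is the theorem of Konno and Lin \cite{KL} on manifolds that dissolve after one stabilization. Fact (5) is Wall's theorem \cite{Wall}. Fact (6) is the gluing formula of Baraglia and Konno \cite[Theorem 1.1]{BK} with base $S^1$. For $\rho$ one can take the product of two reflections, isotoped to be the identity on a ball.

The next lemma is the construction of \cite{BK}, which follows \cite{Ru98}. We include the proof for completeness.

\begin{lemma}\label{lem:diffeo}
Let $Z_0$ be $S^4$ or a connected sum of $S^2$-bundles over $S^2$, and let $Z=Z_0\,\#\,N(S^2\times S^2)$, with $N\geq 3$ as in Fact {\rm(4)}. Then there are a class $c\in\CC(Z)$ and an orientation-preserving diffeomorphism $f$ of $Z$, acting trivially on homology, such that $SW(f,c)=1$.
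\end{lemma}

\begin{proof}
Put $X_1=X$ and $X_0=Z_0\,\#\,(N-1)(S^2\times S^2)$, so that $Z\cong X_i\#(S^2\times S^2)$ for $i=0,1$. The intersection forms of $X_0$ and $X_1$ are indefinite, with the same rank, signature and type, so they are isomorphic. By Fact (5), we may adjust the identification of $Z$ with $X_0\#(S^2\times S^2)$ so that the two descriptions induce the same splitting of $H^2(Z)$.

Let $f_i=\mathrm{id}_{X_i}\#\rho$, regarded as a diffeomorphism of $Z$. The two maps induce the same involution of $H^2(Z)$, so $f=f_1\circ f_0$ acts trivially on homology. Let $c$ be the class on $X_1$ given by Fact (4), extended by zero. With $g=b^+(Z)$ we have $c^2=2\chi(X_1)=4g$, so $c\in\CC(Z)$, and both $f_i$ fix $c$.

The manifold $X_0$ has positive scalar curvature and $b^+>1$, so its Seiberg--Witten invariants vanish. Fact (6) gives $SW(f_0,c)=0$ and $SW(f_1,c)=1$. By \eqref{eq:torus} and additivity, $SW(f,c)=1$.
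\end{proof}

\subsection{Regluing}

\begin{proposition}\label{prop:reglue}
Suppose that a closed simply connected $5$-manifold $M$ has a Morse function of genus $g$ whose middle level is one of the manifolds $Z$ of Lemma \ref{lem:diffeo}. Then $M$ has infinitely many pairwise inequivalent irreducible Morse functions of genus $g$.
\end{proposition}

\begin{proof}
Let $\HH$ be the corresponding handle decomposition, with sphere systems $A$ and $B$, and let $f$ and $c$ be as in Lemma \ref{lem:diffeo}. Cut $M$ along $Z$ and reglue by $f^k$. The result is a closed simply connected $5$-manifold $M_k$ with a Morse function of genus $g$. Its handle decomposition $\HH_k$ has middle level $Z$ and sphere systems $A$ and $f^k(B)$.

First we identify $M_k$. The group $H_2(M_k;\Z)$ is the quotient of $H_2(Z;\Z)$ by the classes of $A$ and $f^k(B)$. Since $f$ acts trivially on homology, this quotient does not depend on $k$. The homomorphism $w_2\colon H_2(M_k;\Z)\to\Z/2$ is induced by $w_2(Z)$, so it does not depend on $k$ either. Barden \cite{Barden} proved that the pair $(H_2,w_2)$ determines a closed simply connected $5$-manifold up to diffeomorphism. Hence $M_k\cong M$.

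Next we compute the invariant. Choose $c$-essential spheres $A_i$ and $B_j$. By parts (a) and (c) of Proposition \ref{prop:count},
\[
n_c(\HH_k)=n_c\big(A_i,f^k(B_j)\big)=n_c(\HH)+k\cdot n_c\big(B_j,f(B_j)\big).
\]
By part (d), the integer $n_c(B_j,f(B_j))$ is odd, and in particular non-zero. So the integers $\|\HH_k\|$ tend to infinity with $k$. Pass to a subsequence along which they are positive and strictly increasing, and apply Proposition \ref{prop:invariant}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:sphere} and \ref{thm:general}]
By \cite{Barden}, the manifold $M$ has a Morse function of some genus $g_0$. By Fact (2), its middle level $Z_0$ is $S^4$ or a connected sum of $S^2$-bundles over $S^2$. Creating $N$ pairs of index $(2,3)$ gives a Morse function of genus $g_0+N$ with middle level $Z_0\,\#\,N(S^2\times S^2)$. By Fact (4), Proposition \ref{prop:reglue} applies for infinitely many $N$. This proves Theorem \ref{thm:general}.

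Taking $M=S^5$ gives an irreducible Morse function of positive genus. A function with two critical points has middle level $S^4$, and $b_2$ of the middle level can decrease only at a death of index $(2,3)$. So every generic path from our function to one with two critical points contains such a death, and therefore a birth. This proves Theorem \ref{thm:sphere}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:perfect}]
The manifold $\#_g(S^2\times S^3)$ is the double of $\natural_g(S^2\times D^3)$. It therefore has a Morse function of genus $g$ with middle level $\#_g(S^2\times S^2)$. By Fact (4) with $Z_0=S^4$, Proposition \ref{prop:reglue} applies for infinitely many $g$. The resulting functions have $2g+2$ critical points, which is the sum of the Betti numbers.
\end{proof}

The proof gives somewhat more than irreducibility. In our examples there are no $1$- or $4$-handles, so all the spheres $A_i$ and $B_j$ are essential. Since $\alpha(\HH)\neq\beta(\HH)$, every $A_i$ meets every $B_j$, and this remains true after any sequence of isotopies and handle slides. In the language of Hempel \cite{Hempel}, these are Heegaard diagrams of infinite distance. Nothing of the kind can happen in dimension three, where the curve complex of a surface of genus at least two is connected. By contrast, Proposition \ref{prop:count} and Lemma \ref{lem:diffeo} show that for infinitely many $g$ the sphere graph of $\#_g(S^2\times S^2)$ has infinitely many components.

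\begin{thebibliography}{HKW03}

\bibitem[AR25]{AR} D. Auckly and D. Ruberman, {\em Families of diffeomorphisms, embeddings, and positive scalar curvature metrics via Seiberg-Witten theory}, arXiv:2501.11892.

\bibitem[Ba20]{Baraglia} D. Baraglia, {\em An adjunction inequality obstruction to isotopy of embedded surfaces in $4$-manifolds}, arXiv:2001.04006.

\bibitem[BK20]{BK} D. Baraglia and H. Konno, {\em A gluing formula for families Seiberg-Witten invariants}, Geom. Topol. 24 (2020), 1381--1456; arXiv:1812.11691.

\bibitem[Ba65]{Barden} D. Barden, {\em Simply connected five-manifolds}, Ann. of Math. 82 (1965), 365--385.

\bibitem[Ce70]{Cerf} J. Cerf, {\em La stratification naturelle des espaces de fonctions diff\'erentiables r\'eelles et le th\'eor\`eme de la pseudo-isotopie}, Publ. Math. IH\'ES 39 (1970), 5--173.

\bibitem[Do87]{Donaldson} S.K. Donaldson, {\em Irrationality and the $h$-cobordism conjecture}, J. Differential Geom. 26 (1987), 141--168.

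\bibitem[FS95]{FS} R. Fintushel and R.J. Stern, {\em Immersed spheres in $4$-manifolds and the immersed Thom conjecture}, Turkish J. Math. 19 (1995), 145--157.

\bibitem[FKL24]{FKL} M. Freedman, V. Krushkal and T. Lidman, {\em Spineless $5$-manifolds and the deformation conjecture}, arXiv preprint, 2024.

\bibitem[HKW03]{HKW} B. Hanke, D. Kotschick and J. Wehrheim, {\em Dissolving four-manifolds and positive scalar curvature}, Math. Z. 245 (2003), 545--555; arXiv:math/0306096.

\bibitem[HW73]{HW} A. Hatcher and J. Wagoner, {\em Pseudo-isotopies of compact manifolds}, Ast\'erisque 6 (1973).

\bibitem[He01]{Hempel} J. Hempel, {\em $3$-manifolds as viewed from the curve complex}, Topology 40 (2001), 631--657.

\bibitem[Ki25]{Kim} G. Kim, {\em Heegaard diagrams for $5$-manifolds}, arXiv:2505.06887.

\bibitem[Ko22]{Konno} H. Konno, {\em A cohomological Seiberg-Witten invariant emerging from the adjunction inequality}, J. Topol. 15 (2022), 108--167.

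\bibitem[KL22]{KL} H. Konno and J. Lin, {\em Homological instability for moduli spaces of smooth $4$-manifolds}, arXiv:2211.03043.

\bibitem[KM94]{KM} P.B. Kronheimer and T.S. Mrowka, {\em The genus of embedded surfaces in the projective plane}, Math. Res. Lett. 1 (1994), 797--808.

\bibitem[Ma78]{Matumoto} T. Matumoto, {\em On the minimal ordered Morse functions on compact simply-connected manifolds}, Publ. Res. Inst. Math. Sci. 14 (1978), 673--684.

\bibitem[Mi65]{Milnor} J. Milnor, Lectures on the $h$-cobordism theorem, Princeton University Press, 1965.

\bibitem[MS99]{MS} J.W. Morgan and Z. Szab\'o, {\em On the complexity of $h$-cobordisms}, Invent. Math. 136 (1999), 273--286.

\bibitem[Ru98]{Ru98} D. Ruberman, {\em An obstruction to smooth isotopy in dimension $4$}, Math. Res. Lett. 5 (1998), 743--758.

\bibitem[Ru01]{Ru01} D. Ruberman, {\em Positive scalar curvature, diffeomorphisms and the Seiberg-Witten invariants}, Geom. Topol. 5 (2001), 895--924.

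\bibitem[Sm62]{Smale} S. Smale, {\em On the structure of manifolds}, Amer. J. Math. 84 (1962), 387--399.

\bibitem[Ta94]{Taubes} C.H. Taubes, {\em The Seiberg-Witten invariants and symplectic forms}, Math. Res. Lett. 1 (1994), 809--822.

\bibitem[Wa68]{Waldhausen} F. Waldhausen, {\em Heegaard-Zerlegungen der $3$-Sph\"are}, Topology 7 (1968), 195--203.

\bibitem[Wa64]{Wall} C.T.C. Wall, {\em Diffeomorphisms of $4$-manifolds}, J. London Math. Soc. 39 (1964), 131--140.

\end{thebibliography}
\end{document}
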